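# A Very Weak Solution to the Navier–Stokes Equations that Starts from Rest and Stays Bounded in Weak $L^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a nonzero very weak solution to the unforced three-dimensional Navier–Stokes equations which has zero initial datum and finite kinetic energy, and is bounded in time with values in $L^{3,\infty}$. Hence, in this scale-invariant class, very weak solutions need not be Leray–Hopf, unique or regular, however smooth their data.

## 1. Introduction

The subject of this paper is the initial value problem
$$\partial_tu+\operatorname{div}(u\otimes u)=\Delta u-\nabla p,\quad \operatorname{div}u=0\quad\text{in }\mathbb R^3\times(0,\infty),\qquad u(\cdot,0)=u_0. \tag{1.1}$$
We call a solenoidal, locally square integrable field $u$ a *very weak solution* if
$$\iint u\cdot(\partial_t\varphi+\Delta\varphi+u\cdot\nabla\varphi)=-\int u_0\cdot\varphi(0)$$
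for all solenoidal $\varphi\in C_0^\infty(\mathbb R^3\times[0,\infty))$. It is a *Leray–Hopf solution* if it is also weakly continuous in $L^2$ and $\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\le\|u_0\|_2^2$.

Scale-invariant bounds tend to make the two notions agree. Very weak solutions are unique in the classes
$$L^r(0,T;L^s),\quad \frac2r+\frac3s=1,\ \ 3<s<\infty,\qquad\text{and}\qquad C([0,T];L^3); \tag{1.2}$$
see [FJR, FLT, LM]. Galdi [G] proved that a solution in one of these classes is Leray–Hopf as soon as $u_0\in L^2$. In particular, it vanishes if $u_0=0$. He also asked what happens at the endpoint when continuity in time is weakened to boundedness.

The endpoint class that admits point singularities of the natural strength $|x|^{-1}$ is $L^\infty(0,T;L^{3,\infty})$. Solutions that are small in it are unique [Me]. As far as we know, it has been open whether smallness can be dropped when the datum is smooth, or even zero.

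The known counterexamples do not decide this. Those obtained by convex integration [BV, BCV, CL] lie in supercritical spaces. The critical examples of Coiculescu and Palasek [CP], Cheskidov, Dai and Palasek [CDP] and Fujii [F] lie in $BMO^{-1}$ or in Besov spaces without positive smoothness. Hou, Wang and Yang [HWY] and Hou, Qin, Song and Zhang [HQSZ] obtain non-uniqueness at the level of $L^\infty(0,T;L^{3,\infty})$. However, their data are singular and all their solutions are Leray–Hopf.

Our purpose is to show that smallness cannot be dropped.

**Theorem 1.1.** *Problem (1.1) with $u_0=0$ has a very weak solution $u\in C([0,\infty);L^2(\mathbb R^3))$, $u\not\equiv0$, with the following properties.*

*(a) $\sup_{t\ge0}\big(\|u(t)\|_{L^{3,\infty}}+\|u(t)\|_{\dot B^{1/2}_{2,\infty}}\big)<\infty$.*

*(b) There is $C_0$ such that, for every $t\ge0$ and $\lambda>0$, the set $\{|u(t)|>\lambda\}$ is covered, up to a null set, by at most $C_0$ balls of radius $C_0/\lambda$.*

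*(c) $u$ is smooth outside a compact set of times of Hausdorff dimension less than one.*

By embedding, $u$ is also bounded in $\dot B^{3/p-1}_{p,\infty}$ for all $2\le p\le\infty$, and in $BMO^{-1}$. The theorem has the following consequences.

**Corollary 1.1** (Failure of the Leray–Hopf property). *The solution $u$ violates the energy inequality, and $\nabla u\notin L^2(\mathbb R^3\times(0,T))$ for large $T$.*

**Corollary 1.2** (Non-uniqueness). *Let $\bar u\in C([0,T];H^2)$ solve (1.1) and let $0<t_0<T$. Then $\bar u$ is the limit in $C([0,T];L^2)$ of very weak solutions $u\neq\bar u$ that belong to $L^\infty(0,T;L^{3,\infty})$ and equal $\bar u$ on $[0,t_0]$.*

**Corollary 1.3** (Singularities). *The solution $u$ is unbounded. At any given time, it is unbounded near at most $C_0$ points.*

The proof rests on a forced flow of unit size, which we call a *pump*, whose time-integrated momentum flux is $q\,e\otimes e$. Its force is supplied by finitely many smaller copies of itself, of sizes $\ell_i$. Their forces are supplied in the same way, and so on. Property (b) allows only boundedly many copies of each size at one time, and a copy of size $\ell$ lasts a time of order $\ell^2$. We therefore need
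$$\sum_i\ell_i^2\ll1. \tag{1.3}$$
This sum scales like the momentum fed into the pump, so the pump must return more momentum than it consumes. Transport and diffusion only break even. The gain comes from thin, fast jets running along curved sheets: the pressure passes their centrifugal force to the slow fluid between them.

Several ideas are borrowed.

- Passing a shear to a lower frequency while viscosity removes the higher one follows [CP, CDP].
- Stirring a passive velocity component follows [BD]; see also [ChL].
- Integrated anisotropic stress is the quantity transmitted between scales in [HQSZ].
- Slender flows with residuals of arbitrarily high order occur in OpenAI's forced blow-up construction; see [LR].
- Transporting a stress potential up to a commutator comes from the gluing step in [BDSV].
- The greedy rule in Lemma 2.4 is modelled on the cup game of [DS].

Section 2 constructs the pump and shows how smaller copies replace its force. Section 3 assembles the copies. A kinematic lemma is proved in the Appendix.

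## 2. Preparatory Results

Write $\mathcal H=\partial_t-\Delta$ and $a\odot b=\frac12(a\otimes b+b\otimes a)$. On symmetric tensors set $\mathcal D=\mathbb P\operatorname{div}$, where $\mathbb P$ is the Leray projector. Thus $\mathcal DS=\mathcal DS^\circ$, where $S^\circ$ is the trace-free part of $S$. Let $\varrho_\rho$ be a radial mollifier supported in $B_\rho$, and put $\mathcal D_\rho=(1-\varrho_\rho*)\mathcal D$. The kernel of $\mathcal D$ is harmonic away from $0$, so the kernel of $\mathcal D_\rho$ is supported in $\overline{B_\rho}$.

There is one large parameter $M$, a power of $2^{20}$. The other small and large parameters are fixed powers of $M$, up to constants. Their exponents are chosen in order of appearance, and $M$ is fixed last. Constants are independent of $M$, and $X\lesssim Y$ means $X\le C(\log M)^CY$.

An error is *flat* if it is $O(M^{-k})$, together with any fixed number of derivatives, where $k$ can be made as large as required by taking more steps of a finite iteration. Since all iterations in Lemmas 2.1 and 2.2 are finite, loss of derivatives in them is harmless. Symbols introduced inside a proof are local to it.

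We first construct the momentum amplifier on a torus. Let
$$\phi=M^{-k_1},\qquad A=M^{k_2},\qquad \varepsilon=M^{20}/A,$$
where $k_1$ is a large multiple of $4$ and the integer $k_2$ is much larger than $k_1$.

**Lemma 2.1.** *On $(\mathbb R/\varepsilon^{-1}\mathbb Z)^3\ni(x,y,z)$ there is a solenoidal, mean-zero field $u^\sharp$, continuous and piecewise smooth in $t\ge0$, with $u^\sharp(0)=0$. There are also a set $E\subset[0,1]$ of $O(\log M)$ times, with $0\in E$, and an interval $I$ between two consecutive points of $E$, such that the following holds. Put*
$$R^\sharp=2\nabla^{\rm sym}\Delta^{-1}\big(\mathcal Hu^\sharp+\mathcal D(u^\sharp\otimes u^\sharp)\big),\qquad \tau^\sharp=\operatorname{dist}(t,E)+M^{-11}A^{-2},$$
$$\sigma^\sharp=\min\{1,\phi(1+A^{1/2}\tau^\sharp)^{1/2}\},\qquad \mu^\sharp=\Big(\frac{M^{11/2}\phi A}{\sigma^\sharp\tau^\sharp}\Big)^{2/3}.$$

*(i) For $t\le t_E:=\max E$ with $t\notin I$, the function $|\nabla u^\sharp|+|R^\sharp|$ has supremum $\lesssim\mu^\sharp$ and spatial mean $\lesssim\mu^\sharp\sigma^\sharp$.*

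*(ii) On $I$, $|\nabla u^\sharp|\le\phi^{-C}A$ and $|R^\sharp|\le\phi^{-C}$, with $C$ absolute.*

*(iii) For $t\ge t_E$, $u^\sharp=M^6\phi A\,U(\varepsilon x,\varepsilon^2(t-t_E))e_z$, where $U$ solves the heat equation and is bounded in $C^\infty$ uniformly in $M$. Moreover $\int_0^1U(\xi,0)\cos2\pi\xi\,d\xi$ has a nonzero limit as $M\to\infty$.*

*(iv) $u^\sharp$ is the member $a=1$ of a smooth family, $a\in[0,1]$, that vanishes at $a=0$ and satisfies all the above except the last sentence of (iii). Each derivative in $(x,y,z,a)$ of $u^\sharp$ and $\partial_tu^\sharp$ is bounded by a power of $M$.*

The gap between the exponents $11/2$ and $6$ is the gain that will give (1.3).

*Proof.* Exponents denoted by $C$ in this proof are absolute.

*Step 1: the ansatz.* Let $\xi=\varepsilon x$, and let $\zeta(\xi,t)$ be 1-periodic with $\zeta(\cdot,0)=\zeta_0=\cos2\pi\xi$. Set
$$z'=z-\zeta/\varepsilon,\qquad \mathbf t=e_x+\zeta_\xi e_z,\qquad \mathbf n=\nabla z'=e_z-\zeta_\xi e_x,\qquad g=|\mathbf t|,\qquad g_0=g|_{t=0}.$$
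Then $e_z=g^{-2}(\zeta_\xi\mathbf t+\mathbf n)$. All fields have period $1/\phi$ in $z'$. We write $\langle\cdot\rangle$ for the mean in $y$, and a bar for the mean in $(y,z')$.

Let $\gamma$ be $g_0$ or $1$, and put $n=z'/\gamma$. Take functions $f,\Psi$ of $(\xi,y,n,t)$, compactly supported in $n$ within a period if $\gamma=g_0$. Define
$$u=\varepsilon^{-1}\zeta_te_z+w\mathbf t+v_0+v,\qquad w=f/\gamma-\overline{f/\gamma},\qquad v=\operatorname{curl}(\gamma\Psi\mathbf t/g^2), \tag{2.1}$$
$$v_0=\varepsilon\gamma^{-2}\gamma_\xi z'f\,e_z+\partial_y^{-1}(k_0-\langle k_0\rangle)e_y+e_z\int_0^{z'}\langle k_0\rangle,\qquad k_0=-\varepsilon\big(f_\xi/\gamma-\overline{f_\xi/\gamma}\big).$$
Since $\operatorname{div}(w\mathbf t)=\varepsilon\partial_\xi w|_{z'}$, the field $u$ is solenoidal. Also $\bar u_x=0$. When $w$ is independent of $y$, $v_0$ does not depend on the choice of $\gamma$.

Up to a term carrying a factor $\varepsilon$, we have $v=\Psi_ne_y-\gamma g^{-2}\Psi_y\mathbf n$. Thus $v$ moves the point $(y,n)$ with velocity $(\Psi_n,-\Psi_y)$. With $D=\partial_t+u\cdot\nabla$,
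$$Du=(Dw)\mathbf t+\big(\varepsilon^{-1}\zeta_{tt}+2w\zeta_{\xi t}+\varepsilon w^2\zeta_{\xi\xi}\big)e_z+D(v+v_0)+v_x(\zeta_{\xi t}+\varepsilon w\zeta_{\xi\xi})e_z. \tag{2.2}$$

We always impose the mean momentum law
$$\partial_t\bar u_z+\varepsilon\partial_\xi\overline{u_xu_z}=\text{flat}. \tag{2.3}$$
It then suffices to write $Du-\Delta u$ as $\operatorname{div}S+\nabla P$ plus a function of $(\xi,t)$, where $S$ is any matrix field obeying the bounds claimed for $R^\sharp$. Indeed, we may subtract $\bar S$ from $S$. The mean of the $x$-component is a gradient, and the mean of the $z$-component is controlled by (2.3). Finally, the zero-order operator taking $S$ to $R^\sharp$ costs only $\log M$ in $L^1$ and $L^\infty$, because $R^\sharp$ has polynomially bounded derivatives.

We use two elementary rules.

- **(R1)** A force $k$ supported in $|z'|\le C\delta$, with $y$-period at most $\delta$, equals $\bar k+\operatorname{div}S$ with $|S|\le C\delta\|k\|_\infty$. If $\bar k=0$, then $S$ is supported in the same layer.
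- **(R2)** For a normal force $k\mathbf n$ with $y$-period $l$, the part $(k-\langle k\rangle)\mathbf n$ is the $y$-derivative of a field of size $l\|k\|_\infty$ supported in the same layer. Also $(\langle k\rangle-\bar k)\mathbf n=\nabla P-\varepsilon P_\xi e_x$, where $P=\int_0^{z'}(\langle k\rangle-\bar k)$.

The flow consists of a short *transition* that creates jets, a *flight* on the interval $I$, and further transitions that remove the jets.

*Step 2: transitions.* A transition has parameters $(\gamma,\delta,B,\lambda_0,\lambda_1)$ of one of two types:
$$\text{I}:\ (g_0,1,A,1,M^{10}),\qquad\quad \text{II}:\ (1,\delta,M^C\phi A,M^6,\phi^{-3/4}),\quad 1\le\delta\le1/\phi .$$
We apply Lemma A.1 to $\delta f/B$ as a function of $(y/\delta,n/\delta)$. There $K=M^{1/20}$, and $J$ is the first index with $\lambda_J\ge B$. A move of level $j$ is carried out smoothly in time $t_j$, where
$$t_j=\delta^2(B\lambda_{j-1})^{-1/2}\lambda_j^{-1},\qquad m_j:=B\lambda_j/\delta^2 .$$
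A shear is generated by a stream function $\Psi$. In the non-periodic case, $\Psi$ is cut off between $|n|=3\delta$ and $|n|=4\delta$, away from the support of $f$. Hence
$$|v|^2\le Cm_j\lambda_j/\lambda_{j-1},\qquad|\Psi_t|\le Cm_j,\qquad|\nabla u|\le CK^2m_j,\qquad \varepsilon|w|+|v_0|\le M^C,$$
and $|\nabla u|\le M^C$ outside the layer $|n|\le4\delta$.

The transitions last at most $A^{-2/5}$ in total. In (2.3), $\zeta_t=\varepsilon(\bar u_z-\bar v_{0z})$, and $\varepsilon^2\overline{u_xu_z}$ is $M^C$ times a uniformly smooth function of $\xi$ and the $\xi$-derivatives of $\zeta$. So each Picard step for $\zeta$ gains $M^CA^{-4/5}$, and finitely many steps give (2.3). During the transitions, $\zeta$ and $\zeta_t$ change by $O(A^{-1/3})$ in $C^\infty$.

Call a force *negligible* if it equals $k+\operatorname{div}S$ with $|k|+|S|\le A^{-1/4}m_j$. Since $m_j\ge\phi^3A$, every term of (2.2) containing $v$ together with $\varepsilon$, $v_0$ or $\zeta_{\xi t}$ is negligible. So is $Dv_0$, because $\partial_tf$ is a divergence in $(y,n)$. Here $\xi$-derivatives are taken at fixed $n$; passing to fixed $z'$ adds only $z'$-derivatives of terms of the same size. The terms $\varepsilon P_\xi e_x$ from (R2) are negligible too. What remains is the following.

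- The viscous term, $\partial_tv$, and $\gamma^{-1}(f_t+\Psi_nf_y-\Psi_yf_n)\mathbf t$, which vanishes during a shear. Apart from negligible terms, they are divergences of $O(K^2m_j)$ fields supported in the layer.
- The term $\operatorname{div}(v\otimes v)$. For $j\ge2$ it has the same form. For $j=1$ it has that form up to a normal force of size $m_1\lambda_1/\delta$ and $y$-period $\delta/\lambda_1$, which (R2) turns into a stress $O(m_1)$.
- The curvature terms
$$\mathcal C=(\varepsilon w\,\partial_\xi w|_{z'}+v_0\cdot\nabla w)\,\mathbf t+(2w\zeta_{\xi t}+\varepsilon w^2\zeta_{\xi\xi})e_z .$$

Suppose $\zeta\equiv\zeta_0$, $\gamma=g_0$, and $f$ is independent of $\xi$ with zero mean. Then the first bracket in $\mathcal C$ equals $-\varepsilon w^2g_{0\xi}/g_0$ and cancels the tangential part of the second, so
$$\mathcal C=\varepsilon w^2\zeta_{\xi\xi}\,g^{-2}\mathbf n. \tag{2.4}$$
By (R2) this gives a stress of size $K^2\varepsilon A^2/M^{10}=K^2m_1$ in the layer.

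Fix an even $W\in C_0^\infty(-1,1)$ with $W\ne0$ and $\int W=0$. The first transition is of type I and takes $f$ from $0$ to $AW(n)$. During it, (2.4) holds up to a negligible error.

*Step 3: the flight.* Now $\Psi=0$, and $w$ is even in $z'$ and independent of $y$. The flight lasts $M^{-14}$; let $s\in[0,1]$ be the rescaled time. Introduce a material label $\alpha$ by $z'=\int_0^\alpha H$, and write $gw=A(V_\infty(\xi,s)+V(\xi,\alpha,s))$, with $V$ supported in $|\alpha|\le1$. Consider
$$\begin{aligned}
&V_s+M^6g^{-1}\big((V+V_\infty)V_\xi+VV_{\infty\xi}\big)+g^{-1}g_sV=M^{-14}(gH^{-1}\partial_\alpha)^2V,\\
&H_s+M^6\big(g^{-1}H(V+V_\infty)\big)_\xi=0,\qquad V_\infty=-\phi\int VH\,d\alpha,\\
&\zeta_{ss}+M^{12}\Big(g^{-2}\zeta_\xi\Big(\phi\int V^2H\,d\alpha-V_\infty^2\Big)\Big)_\xi=0 .
\end{aligned}\tag{2.5}$$
The first equation says that the tangential component of the first two terms of (2.2), minus $g^2w_{z'z'}\mathbf t$, is independent of $z'$. The next two say $D\alpha=0$ and $\bar w=0$. The last is (2.3), because $v_0$ is odd.

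Substitute $V=W+M^{-14}V_1$, $H=g_0(1+M^{-8}H_1)$ and $\zeta=\zeta_0+M^{12}\phi\zeta_1$. With $\mathcal X=\partial_s+M^6Wg_0^{-1}\partial_\xi$, the system becomes
$$\mathcal XV_1=W''+\cdots,\qquad \mathcal XH_1+g_0^{-1}V_{1\xi}=\cdots,\qquad \zeta_{1ss}=-\|W\|_2^2(\zeta_{0\xi}/g_0)_\xi+\cdots,$$
with initial data $O(A^{-1/4})$.

We work in the class defined by $|\partial_\xi^i\partial_\alpha^j\,\cdot\,|\le C_{ij}M^{6j}$. In the arclength variable of $\zeta_0$, the propagator of $\mathcal X$ is translation by $M^6sW(\alpha)$, so it preserves this class. The dots stand for $M^{-2}$ times expressions in $(V_1,H_1,\zeta_1,\zeta_{1s})$ that are bounded and Lipschitz on bounded subsets of the class. The largest of these terms are $M^{-14}\partial_\alpha^2V_1$ and $M^{-8}W'\partial_\alpha H_1$. Hence finitely many Picard steps solve (2.5) up to flat errors, preserving parity and support.

By (R2) the normal force is a gradient up to $O(\phi^{-C})$. The other terms of $Du-\Delta u$ not accounted for in (2.5) are also $O(\phi^{-C})$. With (R1) this proves (ii).

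Replace $\phi$ and the initial data by zero in the equations for $V_1$ and $H_1$. The iterates are then independent of $\xi$, $H_1=0$, and $V$ is a Taylor polynomial of the heat flow of $W$. The actual iterates differ from these by $O(M^C\phi)$. So at the end of the flight
$$f=A(W_1(n)+e),\qquad \int W_1=0,\qquad|\partial_\xi^i\partial_n^je|\le C_{ij}M^C\phi M^{6j},$$
with $W_1$ bounded in $C_0^\infty$. Also
$$\varepsilon^{-1}\zeta_t=M^6\phi A\big(-\|W\|_2^2(\zeta_{0\xi}/g_0)_\xi+o(1)\big).$$
Since $\int(\zeta_{0\xi}/g_0)_\xi\,\zeta_0=-\int\zeta_{0\xi}^2/g_0\ne0$, this gives (iii) once the jets have been removed.

*Step 4: removal.* A type I transition, using the last assertion of Lemma A.1, takes $f$ to $A\tilde e$. By linearity, $\mathcal C$ differs from (2.4) by a function of $(\xi,t)$ and by $k+\operatorname{div}S$, where $k$ and $S$ are $O(M^C\phi A)$ and supported in the layer.

Write $k=k'\mathbf t+k''\mathbf n$. The normal part is handled by (R2). For the tangential part, let $\beta\in C_0^\infty(-1,1)$ have integral one, and add $Q_1(\xi,t)\beta(n)$ to $f$, where $\partial_tQ_1=-\int\langle k'\rangle dz'$. Here $k'$ is evaluated with $\zeta,\zeta_t$ frozen at the end of the flight, which causes a negligible error. The tangential force now has zero mean, and (R1) gives a small stress in the layer. Since $|Q_1|\le M^C\phi A^{1/2}$, the extra flux $vQ_1\beta$ is $O(m_j)$, and the other new terms are negligible.

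Switch to $\gamma=1$. The profile is now independent of $y$, of size $M^C\phi A$, and supported in $|n|\le32$. Let $Q(\xi)$ be its integral and $\beta_\delta=\delta^{-1}\beta(\cdot/\delta)$. Type II transitions take it to $Q\beta_{16}$, and then from $Q\beta_\delta$ to $Q\beta_{2\delta}$ for $\delta=16,32,\dots,1/(16\phi)$. A last, periodic one with $\delta=1/\phi$ takes it to the constant $\phi Q$. Then $w=v_0=0$, and we continue by the heat flow. In type II transitions $|w|\le KB/\delta$ and $|\zeta_{\xi t}|\le M^C\phi$, so (R1) gives $\mathcal C=\bar{\mathcal C}+\operatorname{div}O(M^C\phi^2A)$.

*Step 5: the bounds.* Let $E$ be the set of endpoints of all moves. Both $\mu^\sharp$ and $\mu^\sharp\sigma^\sharp$ decrease with $\tau^\sharp$, so it suffices to check (i) at $\tau^\sharp=t_j$. We have shown that the stress and the gradient are $O(K^3m_j)$ on a volume fraction $O(\phi\delta)$, apart from negligible terms and the last term of Step 4.

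For type I, $m_j^{3/2}t_j\le M^5A$ and $\sigma^\sharp\approx\phi$, which suffices.

For type II, $m_j^{3/2}t_j\le M^C\phi^{5/8}A/\delta$ and $A^{1/2}t_j\le\delta^2\phi^{1/4}$. Hence $\phi\le\sigma^\sharp\le C\phi\delta$, and
$$\frac{m_j}{\mu^\sharp}\le M^C\phi^{5/12},\qquad \frac{m_j\phi\delta}{\mu^\sharp\sigma^\sharp}\le M^C\phi^{1/12},\qquad \mu^\sharp\sigma^\sharp\ge c\,\phi^{15/8}A\ge M^C\phi^2A .$$
This proves (i) for large $k_1$.

For (iv), first scale $W$ smoothly down to $0$, and then scale $\Psi$ down to $0$. All the upper bounds persist. $\square$

The next lemma localizes this flow in a tube and converts its output into a pump. We write $x=(x',x_3)$.

**Lemma 2.2.** *There are small parameters $r,q$, times $t_*=r^{19/5}$ and $t^*\approx q^{1/10}$, and a symmetric tensor $Z$ on $\mathbb R^3\times[0,t^*]$, supported in $B_1$, with $Z(0)=0$. Each spatial derivative of $Z$ and $\partial_tZ$ is bounded by a power of $M$. Put*
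$$G=\mathcal D_1Z,\qquad \Sigma=-\mathcal HZ,\qquad R=G\otimes G-\Sigma .$$
*There are positive functions $\mu,b,\sigma,T$ of $t$, lying between two fixed powers of $M$, such that:*

*(P1) $\|\Sigma\|_{L^1_{x,t}}\lesssim q$ and $\iint\Sigma=q(e_3\otimes e_3+o(1))$. For $t\ge t^*/2$, $\|Z\|_{C^2}+b\lesssim q^{4/5}$.*

*(P2) $\|\nabla G\|_k\lesssim\mu\sigma^{1/k}$ and $\|R\|_k+\|G\|_k\lesssim b\,\sigma^{1/k}$ for $k=1,\infty$.*

*(P3) $b\le q\mu$, $\mu T\ge c$, $\mu\sigma\ge c$ and $T\le t+t_*$. The functions $\mu,b,\sigma$ vary by bounded factors over a time $c/\mu$, and so do $T$ and $b/\mu$ over a time $T$. For $T'\le T(t)$, the averages of $b$ and $b\sigma$ over $[t-T',t]\cap[0,t]$ are $\lesssim$ their values at $t$.*

*(P4) For $t\le t_*$,*
$$b/\mu\ge r^{1/5},\qquad T\mu\sigma\ge r^2,\qquad\|G\|_1\le r^{-1/10},\qquad\int_{|x'|\ge2r}(|\nabla G|+|R|)\le r^{-1}.$$
*For $t\ge t_*$, $\int_0^tb\sigma\lesssim Tb\sigma$.*

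*(P5) $\int_0^{t^*}b\sigma\lesssim q^{11/10}$ and $\int_0^{t^*}\sigma\mu^{5/6}(b/q)^{2/3}\lesssim q^{1/20}$.*

*Proof. Step 1: localization.* Take $r$ so small that every factor $A^C$ below is at most $r^{-1/100}$. Set $d=M^6\phi Ar^2$ and $\Lambda=\varepsilon/d$. After Navier–Stokes rescaling by the length $d$, the final shear of Lemma 2.1 has amplitude $r^{-2}$, direction $e_3$ and period $1/\Lambda$ in $x_1$.

Let $\mathcal HZ^\sharp=R^\sharp-u^\sharp\otimes u^\sharp$ with $Z^\sharp(0)=0$. Then $\mathcal DZ^\sharp=u^\sharp$, $|Z^\sharp|\le A^C$, and the nonzero Fourier modes of $Z^\sharp$ decay exponentially. Let $\Omega=\{|x'|\le r,\ |x_3|\le\frac12\}$. Let $a(x)$ be a cutoff adapted to $\Omega$ and equal to one on $\frac12\Omega$. Let $\chi_0(t)$ decrease from one to zero on $[t_*/2,t_*]$. Define
$$Z_0=\chi_0(t)\,Z^\sharp(x/d,t/d^2;a(x)),\qquad G_0=\mathcal DZ_0 .$$

Expand $Z^\sharp$ in a Fourier series. The symbol of $\mathcal D$ is Lipschitz, so $G_0$ differs from $d^{-1}u^\sharp(x/d,t/d^2;a(x))$ by $O(A^C/r)$. The gradient of this difference is $O(A^Cr^{-3})$. Consequently
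$$G_0\otimes G_0+\mathcal HZ_0=d^{-2}R^\sharp(x/d,t/d^2;a(x))+O(A^C/t_*). \tag{2.6}$$

*Step 2: lowering the frequency.* In Steps 2 and 3, time is measured from the end of the last transition. Let $\vartheta_0e_3$ be the rescaled shear, multiplied by a cutoff that is supported in $\frac12\Omega$ and equal to one on $\frac13\Omega$.

Choose a geometric sequence $1/r=\lambda_0<\dots<\lambda_J=2\pi\Lambda$ with ratio $K'\le M$, $J$ being fixed. Let $x_{(j)}=x_1$ if $J-j$ is even, and $x_{(j)}=x_2$ otherwise. Put $\epsilon_{j+1}=\epsilon_j^2$, $a_j=\prod_{j<i\le J}\epsilon_i$ and $m=a_0$. Here $\epsilon_1$ is so mild a negative power of $M$ that $1/K'\le m^{100}$.

Take nonzero, nonnegative cutoffs $\chi$, adapted to $\frac14\Omega$, and $\beta\in C_0^\infty(1,2)$. Define a horizontal drift by
$$v=\nabla'^\perp\Delta'\Phi,\qquad \Phi=\sum_{j=1}^J\frac{\epsilon_j}{\lambda_j\lambda_{j-1}}\beta(\lambda_j^2t)\,\chi\,\sin(\lambda_{j-1}x_{(j-1)})\sin(\lambda_jx_{(j)}).$$
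Then $v=\mathcal DZ_v$ with $Z_v=2\nabla'^{\,\rm sym}\nabla'^\perp\Phi$.

For a vector field $Y=(Y',Y_3)$, let $Z_1=Z_v+2Y'\odot e_3+Y_3\,e_3\otimes e_3$. Then $G_1:=\mathcal DZ_1=\vartheta e_3+v+\mathsf g$, where
$$\vartheta=\operatorname{div}Y,\qquad \mathsf g=\partial_3Y'-\nabla\Delta^{-1}\partial_3(\vartheta+\operatorname{div}'Y').$$
With $\Theta=\vartheta_0+\vartheta$, we solve, up to flat errors,
$$\mathcal HY'=-\Theta(v+\mathsf g'),\qquad\mathcal HY_3=-(\Theta^2-\vartheta_0^2)-2\Theta\mathsf g_3,\qquad Y(0)=0. \tag{2.7}$$

Put $\bar s=r+\sqrt t$. Write $f=O_j(X)$ if $f=\sum_{k\in\mathbb Z^j}f_k\exp(i\sum_lk_l\lambda_lx_{(l)})$, where for all $\alpha,i,n$
$$|(\bar s\nabla')^\alpha\partial_3^if_k|\le C_{\alpha in}X\,(1+|k|+|x'|/\bar s+|x_3|)^{-n}.$$
These bounds multiply under products. The heat flow from $t'$ to $t$ multiplies them by $C(\bar s(t')/\bar s(t))^2$, and by a further $(t-t')^{-1/2}$ if $\nabla'$ is applied. By the $L^1$ norms of the $\hat f_k$, zero-order multipliers preserve them and $\nabla\Delta^{-1}$ gains a factor $\bar s$. The last two operations lose the spatial decay, but the factor $\Theta$ in (2.7) restores it.

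Stage $j$ is the interval $[\lambda_j^{-2},\lambda_{j-1}^{-2}]$, except that stage $J$ starts at $0$. We claim that at the end of stage $j$, with $c_j$ bounded away from $0$ and $\infty$,
$$r^2\Theta=a_{j-1}\Big(c_je^{t\Delta}\lambda_{j-1}^{-1}\partial_{(j-1)}\big[\chi^{J-j+1}\sin(\lambda_{j-1}x_{(j-1)})\big]+O_{j-1}(\epsilon_j)\Big). \tag{2.8}$$
We also claim that $rY'=O_{j-1}(a_{j-1}\epsilon_j)$ if $j\ge2$, and $rY'=O_0(m)$ if $j=1$.

We argue by descending induction, using Picard iteration for $(r^2\vartheta,rY')=O_j(a_j)$. In stage $j$, $\partial_{(j)}$ costs $\lambda_j$ and $\partial_{(j-1)}$ costs $\lambda_{j-1}$. So, after time integration, the terms containing $v$ have Lipschitz constant $O(\epsilon_j)$. The other terms have Lipschitz constant $O(a_j/(r\lambda_{j-1}))=O(\epsilon_j^2)$. Finitely many steps therefore give a flat residual.

Up to $O_j(a_j\epsilon_j^2)$, $r^2\Theta$ is the heat flow of its main part plus the first-order response to $v$. By the end of the stage, all modes with $k_j\ne0$ are flat. The surviving response comes from the mean of $\cos^2(\lambda_jx_{(j)})$ in the flux $v\Theta$, and is the main term of (2.8). For $j=J$, $c_J\ne0$ by Lemma 2.1(iii). For $j\geq2$, this main term equals a constant times $\chi^{J-j+1}\cos(\lambda_{j-1}x_{(j-1)})$, up to $O_{j-1}(1/K')$. So the induction continues.

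The oscillating main parts contribute only $O(K'^{-2})$ to $\iint\Theta^2$. Hence at $t=r^2$ we also have $Y_3=O_0(m^2/r^2)$.

*Step 3: free decay.* On $[r^2,t^*]$, with $t^*=m^{1/5}$, put $\kappa=mr/\bar s+m^{3/2}$. We iterate in the class $Y'=O_0(\kappa/\bar s)$, $Y_3=O_0(\kappa/\bar s^2)$. There $\vartheta$ has size $\kappa/\bar s^2$ and $\mathsf g$ has size $\kappa/\bar s$. Since
$$\int^t\kappa^2\bar s^{-2}\le Cm^2,\qquad\int^t\kappa^2\bar s^{-1}\le C(m^2r+m^3\bar s),$$
each Picard step gains $m^{1/2}$. The same two integrals then improve $\kappa$ to $mr/\bar s+m^2$.

Every source in (2.7) is localized where $\Theta$ or $\vartheta_0$ is. So, for each $\eta>0$, $Y$ is flat at distance more than $r^{-\eta}\sqrt t$ from $\frac13\Omega$. Let $Z$ be $Z_0+Z_1$, cut off to $B_1$ with a flat error, and let $q=\iint\Sigma_{33}$. By (2.8), $q\approx m^2$, and the other components of $\iint\Sigma$ are $o(q)$. This gives the assertions on $\Sigma$ and $Z$ in (P1).

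Up to flat errors and the effect of $\varrho_1*\mathcal DZ=O(q)$, the tensor $R$ is the sum of (2.6) and
$$(v+\mathsf g)\otimes(v+\mathsf g)+\mathcal HZ_v+2(G_0-\vartheta_0e_3)\odot G_1. \tag{2.9}$$
In stage $j$, the first two terms are $O(K'^2\lambda_j^2)$. In Step 3 they are $O(\kappa^2/\bar s^2)$, and $\|\mathsf g\|_2^2\lesssim\kappa^2$.

The last term of (2.9) vanishes after $t_*$. Before $t_*$ it is $O(A^Cr^{-3})$. To see this, note that $v=0$ outside $\frac14\Omega$, so that (2.7) gives $|\vartheta|\le A^C/r$ where the cutoff in $\vartheta_0$ differs from one.

For $t\le t_*$, (2.7) also gives $\|Z\|_\infty\le r^{-1/4}$. Therefore $|\nabla^k\mathcal DZ|\le Cr^{7/4}|x'|^{-3-k}$ for $|x'|\ge2r$, up to flat errors. This proves the exterior bound in (P4), and $\|G\|_1\le A^C$.

*Step 4: the majorants.* Put $\tau=d^2\tau^\sharp$, $\sigma=r^2\sigma^\sharp+\tau$ and
$$\mu_0=(M^{1/2}\sigma\tau)^{-2/3}.$$
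During the transitions $\mu_0\approx d^{-2}\mu^\sharp$, and we set $\mu_1=b_1=0$. Let $s=d$ during the flight, and $s=\sqrt\tau+1/\Lambda$ after the last transition. At those times put
$$(\mu_1,b_1)=\begin{cases}\big(s^{-2}(s/r^2)^{21/20},\ \ s^{-2}(s/r^2)^{1/8}\big),&s\le r,\\ \big(qs^{-3}+r^{19/20}s^{-4},\ \ qs^{-2}+r^{7/8}s^{-3}\big),&s>r.\end{cases}$$
Finally, set
$$b=\frac{\mu_0^3}{(\mu_0+\mu_1)^2}+b_1,\qquad\mu=\mu_0+\mu_1+\frac bq,\qquad T=\frac\tau2+\frac{d^2}A .$$

Since $s/r^2\ge\phi A$, the spare powers of $s/r^2$ absorb the factors $K'^C$ and $\phi^{-C}$. Also $A^C/t_*\le\phi b$ for $t\le t_*$. So (P2) follows from Lemma 2.1, (2.6), (2.9) and the bounds of Steps 2 and 3.

Where $\tau\ge4d^2/A$, all four functions vary by bounded factors over a time $T$. Elsewhere $\sigma\approx\phi r^2$ and $b\approx q\mu\approx\mu_0$, which is proportional to $\tau^{-2/3}$. This singularity is integrable and occurs at $O(\log M)$ times, which gives the averaging property. The other inequalities in (P3), and the first two in (P4), are read off from the formulas. For $\tau\ge\Lambda^{-2}$ we have $b\approx b_1$, and $\tau b_1\sigma$ grows like a positive power of $\tau$. Earlier times contribute at most $A^Cr^2$ to $\int b\sigma$. This gives the rest of (P1) and (P4), and the first bound in (P5).

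For the second bound in (P5), Young's inequality gives
$$\mu^{5/6}(b/q)^{2/3}\le C\big(q^{-3/2}\mu_0^{3/2}+\mu_1^{5/6}(b_1/q)^{2/3}+(b_1/q)^{3/2}\big).$$
The first term contributes $q^{-3/2}M^{-1/2}\int dt/\tau\lesssim q$. The flight, and each dyadic range with $s\le r$, contribute at most $Cq^{-3/2}(s/r^2)^{-1/24}\le q$ through the other two terms. A dyadic range with $s>r$ contributes at most $C(q+q^{5/6}s^{1/6}+s)$. Since $s\le Cq^{1/20}$, (P5) follows. $\square$

We now replace the force $\mathcal DR$ by smaller pumps. Set $\theta=q^{1/200}$ and $R_0=(\log M)^2$. Given a cutoff $\chi$ and a length $\rho$, define
$$\mathcal L(F,N)=(1-\chi)F+\varrho_\rho*(\chi F)+(1-\varrho_\rho*)[\mathcal H,\chi]N .$$
Then $\int\mathcal L\,dx=\int F\,dx$, and
$$\mathcal HN=-F\quad\Longrightarrow\quad\mathcal H\,\mathcal D_\rho(\chi N)+\mathcal DF=\mathcal D\mathcal L(F,N). \tag{2.10}$$

A stress $L=L'+L''$ is of *pump type*, with direction $e\in\mathbb S^2$, if it is supported in $B_{3R_0}\times[0,1]$ and
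$$\|L\|_{L^1_{x,t}}\lesssim q,\quad|L'|\le q,\quad\int\|L''\|_{C^{5/3}}dt\le q^{3/4},\quad\iint L^\circ=q\big((e\otimes e)^\circ+o(1)\big).$$
It is of *jacket type*, with size $h$ and strength $a$, if it is supported in $B_{3h}$ for a time at most $h^2/2$ and
$$|L'|\lesssim ah^{-2},\quad\sum_{k\le2}\int\|(h\nabla)^kL''\|_\infty dt\lesssim a,\quad\iint L^\circ=ah^3\big((e\otimes e)^\circ+o(1)\big).$$

The next two lemmas are a priori estimates, and they are causal: their bounds up to time $t$ use the hypotheses only up to time $t$. The value of $\iint L^\circ$ is asserted, and used, only after the time interval of $L$ has ended. The first lemma describes a *jacket*, which spreads the stress of a pump over a larger ball.

**Lemma 2.3.** *Let $c\theta^{-2}\le\rho\le\infty$, let $|v|\le\theta/\rho$ on $B_{3\rho}$, and let $L_0$ be of pump type. Let $\chi$ be a cutoff at scale $\rho$, equal to one on $B_\rho\times[0,\rho^2/4]$ and supported in $B_{2\rho}\times[0,\rho^2/2]$. Suppose*
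$$\mathcal HN=-F,\quad N(0)=0,\qquad V=\mathcal D_\rho(\chi N),\qquad F=L_0+V\otimes V+2v\odot V .$$
*Then $L=\mathcal L(F,N)$ is of jacket type, with size $\rho$, strength $q\rho^{-3}$ and the direction of $L_0$, and*
$$\mathcal HV+\mathcal D(V\otimes V+2v\odot V)=\mathcal D(L-L_0). \tag{2.11}$$
*Moreover $\|V\|_{C^{2/3}}\le\frac14$, $|V|\le C(1+|x|+\sqrt t)^{-4}$, and $\|V(\theta^{-2})\|_{L^2(B_{1/\theta})}\ge cq\theta^{5/2}$. For $\rho=\infty$ we take $\chi=1$, $\mathcal D_\infty=\mathcal D$ and $L=0$.*

*Proof.* Equation (2.11) is (2.10). Let $d=R_0+|x|+\sqrt t$. We argue by continuity in time, assuming $d|V|\le\theta$ and $\|F-L_0\|_{L^1_{x,t}}\le q$. Then $\|N(t)\|_1\lesssim q$.

Let $\mathcal Y(x,t)$ be the scale-invariant $C^{5/3}$ norm of $N(t)$ on $B(x,d/10)$. Splitting the kernel of $\mathcal D_\rho$ into its near and far parts gives
$$d|V|\lesssim\mathcal Y+qd^{-3},$$
and likewise for the scaled $C^{2/3}$ norm of $V$. Interior estimates for the heat equation give
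$$\mathcal Y\lesssim qd^{-3}+\theta\sup\mathcal Y+q^{3/4}\mathbf 1_{\{d\le CR_0\}},$$
where the supremum is over earlier points with comparable $d$. Hence $\mathcal Y\lesssim q^{3/4}$. Iterating the inequality a bounded number of times gives $\mathcal Y\lesssim qd^{-3}$ for $d\ge C'R_0$.

This proves the pointwise bounds on $V$ and $L$, and $\|V\otimes V\|_{L^1_{x,t}}\lesssim q^{3/2}$. The heat kernel bound in $B^1_{1,1}$ gives $\|V\|_{L^1_{x,t}}\le C\rho\|F\|_{L^1_{x,t}}$. Hence $\|F-L_0\|_{L^1_{x,t}}\lesssim\theta q$, which closes the continuity argument and gives $\iint L^\circ$.

At $t=\theta^{-2}$, $N^\circ$ is within $o(q)$ in $L^1$ of $-q(e\otimes e)^\circ$ times the heat kernel. Testing $V$ against a solenoidal field at scale $1/\theta$ gives the lower bound. $\square$

Next we describe how a pump is controlled. By (P3), we can divide $[0,t^*]$ into intervals $J$, called *steps*, with $|J|\approx\theta^7/\mu$. For each step choose powers of two $h$ and $\ell$ such that
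$$h^2\le|J|\le4h^2,\qquad a:=q(\ell/h)^3\approx\theta^6b/\mu,$$
and put $n_J=\lceil\sigma h^{-3}\rceil$. Then $h/\ell\ge c\theta^{-2}$, and (P5) gives the essential inequality
$$\sum_Jn_J\ell_J^2\lesssim\theta^{-13/2}q^{1/20}=o(1). \tag{2.12}$$
Fix a smooth threshold $\kappa\approx\theta^3b/\mu$ with $|\kappa'|\le C\kappa/T$.

Let $\chi=1$ on $B_{R_0}$, with support in $B_{2R_0}$. Given a background $v$, let the trace-free tensor $N$ solve
$$\mathcal HN+G\cdot\nabla N=-F,\quad N(0)=0,\qquad F=\Big(F_0+\sum_iL_i\Big)^\circ, \tag{2.13}$$
where
$$w=\mathcal D_1(\chi N),\qquad F_0=R+\mathcal T+w\otimes w+2v\odot(G+w),$$
$$\mathcal T_{ik}=G_iw_k+G_kw_i-(\mathcal D_1(G_iN))_k-(\mathcal D_1(G_kN))_i .$$

The stresses $L_i$ are placed by the following **rule**. At the start of each step except the last, choose $x_1$ to maximize $|N|$. Then choose $x_2$ to maximize $|N|$ outside $B(x_1,10h)$, and so on. Stop after $n_J$ points, or as soon as the maximum is at most $\kappa$. Let $X_i(t)$ be the trajectory of $G$ issuing from $x_i$. In the frame of $X_i$, the stress $L_i$ is of jacket type, with size $h$ and strength $a$, and is supported within the step. Its direction is a top eigenvector of $N(x_i)$. The supports are disjoint, since $h^2\|\nabla G\|_\infty=o(1)$.

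Let $\chi_1(t)$ decrease from one to zero during the last step, and put $V=\chi_1(G+w)$.

**Lemma 2.4.** *If $|v|\le1$ on $B_{3R_0}$, there is a stress $L$ of pump type with direction $e_3$, given by an explicit formula in $N$, $v$ and the $L_i$, such that*
$$\mathcal HV+\mathcal D(V\otimes V+2v\odot V)=\mathcal D\Big(L-\sum_iL_i\Big). \tag{2.14}$$
*The constants in the bounds for $L$ do not depend on those for the $L_i$. Furthermore $\|V\|_{C^{2/3}}\le M^C$, $|X_i|\le R_0/2$, and*
$$h|v+V-\dot X_i|\le\theta^2\quad\text{on }B(X_i,3h). \tag{2.15}$$

*Proof.* Fix a large even $p$. Write $X\lessapprox Y$ if $X\le C_pM^{C/p}Y$ with $C$ independent of $p$; thus such factors are beaten by any fixed power of $\theta$. We may take $\mu,b,\sigma$ continuous. Assume, up to the current time, that
$$\|N\|_p+\|N\|_\infty\le M^{C_1/p}\kappa,\quad\|N\|_{C^{5/3}}\le\frac b{\theta^2},\quad\|w\|_\infty\le\frac b{\sqrt\mu},\quad\|w\|_2^2\le\frac{\theta b^2\sigma}\mu. \tag{2.16}$$
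We shall improve each bound. The constant $C_1$ is fixed in Step 4.

*Step 1: the source.* The tensor $\mathcal T$ is the symmetrized commutator $[G,\mathcal D_1]N$, and is supported in $B_3$. Each Littlewood–Paley piece $K_j$ of the kernel of $\mathcal D_1$ has $\int|y||K_j(y)|dy\le C$. Frequencies above a large power of $M$ contribute a flat error. Hence $\|\mathcal T\|_k\lessapprox\kappa\mu\sigma^{1/k}$. Using (P2), (2.16), $\mu\sigma\ge c$ and $\|w\|_1\lesssim\|w\|_2$, we get
$$\|F_0\|_k\lesssim b\,\sigma^{1/k},\qquad k=1,\infty. \tag{2.17}$$
Averaged over a step, $\sum L_i$ obeys (2.17) with $b/\theta$ in place of $b$.

*Step 2: smoothness.* Apply a dyadic block $\Delta_j$ to (2.13). We use
$$\|[\Delta_j,G\cdot\nabla]N\|_k\le C\|\nabla G\|_k\|N\|_\infty,\qquad -\int f^{p-1}\Delta f\ge c_p4^j\|f\|_p^p,$$
the second for $f$ with spectrum in $|\xi|\approx2^j$ (see [D]). Integrate from time $\max(0,t-T)$ and use the averaging property in (P3). For $2^jh\ge1$, the two derivatives of $L_i''$ replace the parabolic gain. We obtain $\|\Delta_jN\|_p\lessapprox4^{-j}b/\theta$. By Bernstein's inequality,
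$$\|N\|_{C^{5/3}}\lessapprox b/\theta,\qquad\|\nabla N\|_\infty+\|w\|_\infty\lessapprox(\kappa b/\theta)^{1/2}\approx\theta b/\sqrt\mu. \tag{2.18}$$
This improves two of the bounds in (2.16), and proves (2.15).

Mollify (2.13) at scale $h$. During a step, on a ball of radius $3h$ moving with any trajectory of $G$, the oscillation of $N$ is
$$\lesssim h\|\nabla N\|_\infty+a+h^2\mu\|N\|_\infty\le\theta\kappa .$$
A unit top eigenvector $e$ of a trace-free $N$ satisfies $N:e\otimes e\ge|N|/\sqrt6$. Let $\nu_i>\kappa$ be the value of $|N(x_i)|$ at the start of the step. Then for $k\in\{1,2,p\}$
$$\iint\omega\,|N|^{k-2}N:L_i\ \ge\ c\,\omega(x_i)\,\nu_i^{k-1}ah^3, \tag{2.19}$$
whenever the weight $\omega>0$ is constant up to a factor $1+O(\theta)$ on the support of $L_i$. So, over completed steps, the $L_i$ may be dropped from the $L^1$ and weighted $L^2$ estimates below.

*Step 3: $L^2$ bounds.* Take $\omega=e^{\max(|x|,3)}$. The kernel of $\mathcal D_1$ has compact support, so $\int\omega|w|^2\le C\int\omega(|\nabla N|^2+|N|^2)$. Since $\|N\|_\infty=o(1)$, the energy inequality gives $\int\omega|N|^2\le M^C$ at the ends of steps. By (2.18), all $x_i$ then lie in $|x|\le C\log M$, so a bound of the same form holds inside steps. Interpolation shows that $N$, $\nabla N$ and $w$ are flat for $|x|\ge R_0/2$.

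Next we show
$$\|N\|_2^2\lessapprox\kappa Tb\sigma. \tag{2.20}$$
It suffices to prove this at the ends of steps, because $\int_J\|F\|_2\lesssim a\sigma^{1/2}$. For $t\ge t_*$ it follows from $\|N\|_1\le\int_0^t\|F_0\|_1$ and (P4).

For $t\le t_*$, take a smooth $\psi\approx\min\{1,e^{|x'|/r-R_0}\}$ with $|\nabla\psi|\le C\psi/r$. It is flat for $|x'|\le2r$, and $\psi^2$ is admissible in (2.19) once the drift term is accounted for along the trajectories. Indeed, $\|G\|_\infty\lesssim r\mu$ by (P2) and (P4), so a jacket moves a distance $\lesssim\theta^7r$ in one step, and $h\le\theta r$. The commutator bound of Step 1 gives, up to flat errors,
$$\|\psi\mathcal T\|_1\lesssim\|\psi\nabla G\|_1+r^{-1}\|G\|_1,\qquad\|\psi w\|_2\lesssim\|\psi\nabla N\|_2+r^{-1}\|N\|_2 .$$
Also $\|N\|_2^2\lessapprox\|\psi N\|_2^2+\kappa^2r^2$. Therefore, by (P4),
$$\|\psi N(t)\|_2^2\lessapprox\int_0^t\big(r^{-2}\|\psi N\|_2^2+r^{-11/10}\big).$$
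So $\|\psi N\|_2^2\lessapprox r^{27/10}\le\kappa^2r^2$, and (2.20) follows from $r^2\le T\mu\sigma$.

Now repeat Step 2 in $L^2$, pairing $\|\Delta_jN\|_\infty$ with the $L^1$ norm of the source. Start from a time in $[t-T,t-T/2]$ at which $b\sigma$ does not exceed its average, or from $0$. With (2.20) this gives $4^j\|\Delta_jN\|_2^2\lessapprox\kappa b\sigma/\theta$. Only $O(\log M)$ blocks matter, so $\|w\|_2^2\lessapprox\theta^2b^2\sigma/\mu$. This improves the last bound in (2.16).

*Step 4: the maximum.* From (2.13),
$$\frac1p\frac d{dt}\|N/\kappa\|_p^p\le\kappa^{-p}\Big(\int|N|^{p-1}F_1-\sum_i\int|N|^{p-2}N:L_i\Big),\qquad F_1=|F_0|+C|N|/T .$$
The region $|N|\le2\kappa$ contributes at most $C_pM^C$, with $C$ independent of $p$. On the region $|N|>2\kappa$, (2.17) and (2.20) give $F_1\lessapprox b$ and $\int F_1\lessapprox b\sigma$.

Trace a point of the latter region back along the flow of $G$ to a point $x$ at the start of the step. There are two cases.

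- If $x$ lies within $10h$ of a chosen centre, let $x_i$ be the first such centre. Then $|N|\le2\nu_i$ at the original point. These points fill a volume $O(h^3)$.
- Otherwise all $n_J$ centres were chosen, and $|N|\le2\min_i\nu_i$ at the original point.

Since $\sigma\le n_Jh^3$, the integral of $|N|^{p-1}F_1$ over this region and over the step is
$$\lessapprox bh^5\sum_i\nu_i^{p-1}\approx\theta\,ah^3\sum_i\nu_i^{p-1}.$$
This is dominated by (2.19). So $\|N\|_p\le C_pM^{C/p}\kappa$ at the start of every step. Within a step, $\|N\|_p$ grows by $\lesssim a$. Interpolation with (2.18) gives a bound of the same form for $\|N\|_\infty$. For large $p$ the exponents here do not depend on $C_1$, so a large $C_1$ closes (2.16).

*Step 5: the output.* Since $G$ and the range of $\mathcal D_1$ are solenoidal,
$$\operatorname{div}\mathcal T=\operatorname{div}(2G\odot w)-\mathcal D_1(G\cdot\nabla N).$$
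Also $\mathcal HG+\mathcal D(G\otimes G)=\mathcal D(R+\varrho_1*\Sigma)$. Computing as in (2.10), with $\rho=1$, we obtain (2.14) with
$$L=\chi_1\big(\varrho_1*\Sigma+\mathcal L(F,N)\big)+\chi_1'(1-\varrho_1*)(Z+\chi N)+(\chi_1^2-\chi_1)(G+w)\otimes(G+w).$$
By (P5), $\|F\|_{L^1_{x,t}}\lesssim q^{11/10}/\theta=o(q)$. The terms $(1-\chi)F$ and $[\mathcal H,\chi]N$ are flat. The middle term of $L$ has zero integral, and is bounded by (P1) and (2.18). On the last step, $|G+w|\lesssim q^{4/5}$ and $\Sigma$ has $L^1$ norm $o(q)$. So $L$ is of pump type. $\square$

## 3. Proofs of Theorem 1.1 and its Corollaries

*Proof of Theorem 1.1.* Fix $M$ so large that the lemmas apply and, by (2.12),
$$16\sum_Jn_J\ell_J^2+4t^*\le\tfrac12. \tag{3.1}$$
From now on, constants may depend on $M$.

*The timetable.* We define a tree of pumps. The root has size $1$ and starts at time $1$. A pump of size $\ell$ has, for each step $J$, $n_J$ children of size $\ell\ell_J$. Each child sits in a jacket of size $\ell h_J$. The *nominal* starting times of these children are equally spaced over the first $(\ell h_J)^2/4$ units of time of the rescaled step.

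We fix the actual starting times in order of decreasing size. Round the nominal starting time of each pump of size $\ell$ up to the grid $\ell^2\mathbb Z$. If $n$ pumps of size $\ell$ share a grid time, delay them further by $0,\ell^2/n,\dots,(n-1)\ell^2/n$. The total delay is at most $2\ell^2$, so each jacket stays within its step.

We claim that $n\le n_*$ for a constant $n_*$. Suppose this holds for all larger sizes. Then at most $2(\beta n_*+1)$ pumps of a larger size $\ell'$ start in any interval of length $\beta\ell'^2$, $\beta\le1$. Fix a grid interval of length $\ell^2$ and a step $J$. At most $2(2h_J^2n_*+1)$ parents of size $\ell/\ell_J$ have a nominal start of step $J$ in this interval. Each has at most $4n_J\ell_J^2h_J^{-2}+1$ such starts. By (3.1),
$$n\le\sum_J2(2h_J^2n_*+1)(4n_J\ell_J^2h_J^{-2}+1)\le\tfrac12n_*+C .$$
The claim follows with $n_*=2C$. Consequently
$$\text{at any time, at most }3n_*\text{ pumps of each size are running.} \tag{3.2}$$

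*Finite trees.* Fix $k\geq1$. Put the root in a jacket with $\rho=\infty$ and $v=0$. Each pump of generation less than $k$ evolves by (2.13), after rescaling and rotation to its assigned direction. Its children are positioned by the rule, and those for which no centre is chosen are omitted. Each jacket evolves as in Lemma 2.3, with $L_0$ the stress produced by its pump. A pump of generation $k$ is replaced by $V=0$ and a fixed smooth stress of pump type.

For each pump or jacket, the background $v$ is the sum of the velocities of all its ancestors, minus the velocity of its own frame.

Between consecutive applications of the rule, this is a finite semilinear parabolic system. It is locally solvable for the tensors $N$ in $C^{5/3}$, because all sources are bounded, compactly supported and locally Lipschitz functions of them.

As long as all backgrounds obey the hypotheses of Lemmas 2.3 and 2.4, the conclusions of these lemmas follow by induction from generation $k$ up to the root, with constants that do not deteriorate. These conclusions improve the hypotheses: (2.15) does so for jackets, and $|V|\le\frac14$ does so for pumps. By continuity, the system has a global solution, with bounds independent of $k$.

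Let $u^{(k)}$ be the sum of all the fields $V$. Two members of the tree have disjoint supports unless one is an ancestor of the other. So (2.11) and (2.14) telescope to
$$\mathcal Hu^{(k)}+\mathcal D(u^{(k)}\otimes u^{(k)})=\mathcal DS^{(k)},\qquad\|S^{(k)}\|_{L^1_{x,t}}\le C\sum_{\text{generation }k}\ell^3\le C2^{-k}. \tag{3.3}$$

*Uniform bounds.* Group each pump with the jackets of its children. For a pump of size $\ell$, the group has the form $\ell^{-1}U((x-X)/\ell)$, where $U$ is bounded in $C^{2/3}$ and supported in $B_{3R_0}$. Its block $\Delta_j$ therefore has $L^2$ norm at most $C\ell^{1/2}\min\{1,(2^j\ell)^{-2/3}\}$.

Sum over the dyadic sizes using (3.2), and add the root jacket. This shows that $u^{(k)}(t)$ is bounded in $L^2\cap\dot B^{1/2}_{2,\infty}$, uniformly in $k$ and $t$.

The groups of size at least $1/\lambda$ add up to at most $C\lambda$ pointwise. Every smaller running pump lies within the ball $B(X,3R_0\ell)$ of a running pump of size $\ell\in[c/\lambda,1/\lambda)$. By (3.2), there are boundedly many of those. Together with the decay of the root jacket, this gives (b) for $u^{(k)}$, uniformly in $k$.

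*The limit.* By (3.3), the $u^{(k)}$ are equicontinuous in $H^{-3}$ up to an error $O(2^{-k})$. They also decay uniformly in space. Hence a subsequence converges in $C([0,T];L^2)$, for every $T$, to a very weak solution $u$ that vanishes for $t\le1$.

For fixed $t$ and $\lambda$, the covering in (b) passes to the limit along a further subsequence. It implies the $L^{3,\infty}$ bound, and the Besov bound passes to the limit as well. This proves (a) and (b).

At time $1+\theta^{-2}$ only the root jacket is present. The lower bound in Lemma 2.3 therefore gives $u\not\equiv0$.

Finally, let $\mathcal S_k$ be the union of the closed running intervals of generation $k$ in the timetable, and let $\mathcal S=\bigcap_k\mathcal S_k$. By (3.1), $\sum_Jn_J\ell_J^{2\alpha}<1$ for some $\alpha<1$. Hence $\dim_{\mathcal H}\mathcal S\le\alpha$. Near a time outside $\mathcal S$, only finitely many generations are present, so $u$ is bounded there. A bounded solution in $C_tL^2$ is smooth, and (c) follows. $\square$

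*Proof of Corollary 1.1.* The energy inequality with $u_0=0$ would force $u\equiv0$. Suppose $\nabla u\in L^2(\mathbb R^3\times(0,T))$. Then $\|u\|_4^4\le C\|u\|_{L^{3,\infty}}^2\|\nabla u\|_2^2$ gives $u\in L^4(0,T;L^4)$. By Lions' theorem [L], an energy-class solution in this space satisfies the energy equality. So $u=0$ on $[0,T]$, which is false for large $T$. $\square$

*Proof of Corollary 1.2.* Repeat the construction with a root pump of dyadic size $\ell$, starting at time $t_0$. Place it in a motionless jacket of a fixed size $h$, where $h^2<T-t_0$ and $h(\|\bar u\|_\infty+1)\le\theta/2$. Give this jacket the background $\bar u+W$, where
$$\mathcal HW+\mathcal D(W\otimes W+2\bar u\odot W)=-\mathcal DL,\qquad W=0\ \text{ for }t\le t_0,$$
and $L$ is the stress of the jacket.

The strength of $L$ is $q(\ell/h)^3$. So for small $\ell$ the usual fixed point estimates give $W=O(\ell^3)$ in $L^2\cap L^\infty$ on $[0,T]$. The equations telescope as before. The limit is a very weak solution $u\in L^\infty(0,T;L^{3,\infty})$ with
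$$c\,\ell^{1/2}\le\sup_t\|u-\bar u\|_2\le C\ell^{1/2},$$
where the lower bound comes from Lemma 2.3. Now let $\ell\to0$. $\square$

*Proof of Corollary 1.3.* If $u$ were bounded, it would belong to the classes (1.2) and would vanish. The second assertion follows from (b) by letting $\lambda\to\infty$. $\square$

**Remark 3.1.** The norm in (a) cannot be made small [Me], and $L^\infty(0,T;L^{3,\infty})$ cannot be replaced by $C([0,T];L^3)$ [FLT]. We make no claim about the class $L^\infty(0,T;L^3)$.

**Remark 3.2.** Our solution has infinite dissipation. The theorem therefore does not decide whether every solution in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ obeys the energy inequality. A counterexample along the present lines would need a pump with $\sum\ell_i<1$ in place of (1.3), which we have not constructed.

## Appendix

Let $K=M^{1/20}$. Let $\lambda_0\ge1$, $\lambda_1\ge K\lambda_0$ and $\lambda_{j+1}=K\lambda_j$, $1\le j<J$, be powers of two, with $J$ bounded. Put $\eta=K^{-1/J}$. We consider functions $f(y,n)$ of period $1/\lambda_1$ in $y$ that are either all supported in $|n|\le3$ or all 1-periodic in $n$.

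Such a function has *level* $j$ and *size* $S$ if $|\partial^\alpha f|\le C_\alpha S\lambda_j^{|\alpha|}$ for all $\alpha$. There are two kinds of *moves*.

- A *shear* of level $j$ transports $f$ by the displacement $\eta\lambda_{j-1}^{-1}\sin(2\pi\lambda_jy)$ in the direction $n$, or the same with $y$ and $n$ exchanged.
- A *kick*, counted as a move of level $J$, adds $\operatorname{div}F$ to $f$, where $F$ has level $J$ and size $K/\lambda_J$.

**Lemma A.1.** *Let $f_0(n)$ and $f_1(n)$ have level $0$, size $1$ and equal integrals, and be supported in $|n|\le2$ or periodic. Then a bounded number of moves carries $f_0$ to $f_1$. During a move of level $j$, the function has level $j$ and size $K$. The shears do not depend on the data, and the kicks depend linearly on them.*

*If $e(n)$ has level $1$, size $1$ and the same support, then $f_0+e$ is carried in the same way to $f_1+\tilde e$, where $\tilde e$ is an average of small translates of $e$.*

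*Proof.* We prove the following by descending induction on $j$. Suppose $f_0,f_1$ have level $j-1$ and size $S=\eta^{1-j}$. Suppose $f_1-f_0$ is $\partial_nF$ or $\partial_yF$, with $F$ of level $j-1$ and size $S/\lambda_{j-1}$. Then moves of level at least $\min(j,J)$ carry $f_0$ to $f_1$.

For $j=J+1$, one kick suffices. Otherwise assume $f_1-f_0=\partial_nF$, the other case being symmetric. Introduce a phase $\vartheta\in\mathbb R/\mathbb Z$, and write $[\cdot]$ for the mean in $\vartheta$. Set
$$\varsigma=\sin2\pi\vartheta,\qquad \mathsf Tf=f(y,n-\eta\varsigma/\lambda_{j-1}).$$
Then $[\mathsf Tf_0]-f_0$ is the $n$-derivative of a function of size $S/\lambda_{j-1}$. Moreover
$$[\varsigma\mathsf Tf]=-\frac\eta{2\lambda_{j-1}}\partial_n\mathcal Qf,\qquad\mathcal Qf=2\int_0^1\big[\varsigma^2f(y,n-s\eta\varsigma/\lambda_{j-1})\big]ds .$$
On functions of level $j-1$, the operator $1-\mathcal Q$ multiplies sizes by $\eta$. A truncated Neumann series therefore gives $a$, of level $j-1$ and size $S/\eta$, such that
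$$[\mathsf T(f_0+\varsigma a)]=f_1+\text{flat}.$$

The functions $\varsigma a$ and $\mathsf T(f_0+\varsigma a)-[\mathsf T(f_0+\varsigma a)]$ have zero mean in $\vartheta$. Put $\vartheta=\lambda_jy$. Repeated integration by parts, each step gaining $1/K$, writes each of them as $\partial_yF'$ plus a flat term, where $F'$ has level $j$ and size $S/(\eta\lambda_j)$.

Now add $\varsigma a$ by the induction hypothesis, apply the shear $\mathsf T$, and remove the oscillating part by the induction hypothesis. The flat remainders have zero integral, so kicks take care of them. Supports grow only by $O(\eta)$.

For the last assertion, determine $a$ at level $j=1$ from $f_0$ and $f_1$ alone. At that level, everything depends on $y$ only through $\vartheta$, so the integration by parts is exact even though $e$ has level $1$. The final state is $f_1+[\mathsf Te]$. $\square$
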